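\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Quantized Blow-up Rates]{Quantized Blow-up Rates for the Energy-Critical Heat Flow without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
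We determine the possible rates of finite time, one-bubble blow-up for the energy-critical heat equation in dimensions three and four, with no symmetry assumption and for arbitrary data in the energy space. For some integer $k\ge1$, the scale of the bubble is asymptotic to a multiple of $(T-t)^{2k}$ when $d=3$, and of $(T-t)^k|\log(T-t)|^{-2k/(2k-1)}$ when $d=4$. Thus the list of rates found formally by Filippas, Herrero and Vel\'azquez for radial solutions is complete for all one-bubble solutions. In particular, the bubble cannot collapse to infinite order.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem Setting}
We consider real-valued solutions of
\begin{equation}\label{NLH}
\partial_tu=\Delta u+|u|^{p-1}u,\qquad u(0)=u_0\in\dot H^1(\R^d),\qquad p=\tfrac{d+2}{d-2}.
\end{equation}
This is the $L^2$ gradient flow of $E(u)=\int\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}$. Put $m=\frac{d-2}2$. The rescaling $v[a,\lam](x)=\lam^{-m}v((x-a)/\lam)$ preserves $E$. By \cite{CGS}, the positive stationary solutions are the rescalings of the ground state
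\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-m}.
\]
Suppose that $u$ has a finite maximal time $T$ and stays bounded in $\dot H^1$. Aryan \cite{Ar} proved that $u(t)$ then splits, as $t\to T$, into its weak limit $u^*$ and finitely many stationary solutions concentrated at scales $o(\sqrt{T-t})$. That theorem gives no further information on the scales. We determine the scale when there is one bubble and $d\in\{3,4\}$.

\subsection{Statement of the Main Results}
For an integer $k\ge1$ and small $\tau>0$, let
\[
\lam_k(\tau)=\tau^{2k}\quad\text{if }d=3,\qquad \lam_k(\tau)=\tau^k|\log\tau|^{-\frac{2k}{2k-1}}\quad\text{if }d=4.
\]

\begin{thm}[Quantization of the blow-up rate]\label{main}
Let $d\in\{3,4\}$, and let $u$ solve \eqref{NLH} with maximal time $T<\infty$ and $\sup_{t<T}\|\nabla u(t)\|_{L^2}<\infty$. Assume that
\begin{equation}\label{loss}
\lim_{t\to T}E(u(t))-E(u^*)<2E(W).
\end{equation}
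Then there are an integer $k\ge1$, a constant $c>0$, a sign $\iota$, and a curve $a(t)$ converging in $\R^d$, such that as $t\to T$
\begin{gather*}
u(t)=u^*+\iota W\big[a(t),c\lam_k(T-t)\big]+o_{\dot H^1}(1),\\
\|u(t)\|_{L^\infty}=(1+o(1))\big(c\lam_k(T-t)\big)^{-m}.
\end{gather*}
\end{thm}

Condition \eqref{loss} says exactly that one bubble forms and that it is $\pm W$. No smallness, symmetry or extra regularity of $u_0$ or $u^*$ is assumed. In particular the theorem covers all solutions that stay near the family $\pm W[a,\lam]$, and more generally the following range.

\begin{cor}\label{cor}
Let $d\in\{3,4\}$, and let $u$ solve \eqref{NLH} with maximal time $T$. If
\[
\limsup_{t\to T}\|\nabla u(t)\|_{L^2}^2<2\|\nabla W\|_{L^2}^2,
\]
then either $T=\infty$, or there are an integer $k\ge1$ and $C>0$ such that, as $t\to T$,
\[
\|u(t)\|_{L^\infty}\sim\frac{C}{(T-t)^{k}}\quad(d=3),\qquad
\|u(t)\|_{L^\infty}\sim C\,\frac{|\log(T-t)|^{\frac{2k}{2k-1}}}{(T-t)^{k}}\quad(d=4).
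\]
\end{cor}

\begin{rem}
Solutions with these rates have been constructed for $d=3$ and every $k$ in \cite{dP3}, and for $d=4$, $k=1$ in \cite{Sc,dP4}. We construct no new solutions. We also do not treat several bubbles, or the dimension $d=5$. The proof uses that the nonlinearity is a polynomial.
\end{rem}

\subsection{Background and Motivation}
Filippas, Herrero and Vel\'azquez \cite{FHV} predicted Type II blow-up for \eqref{NLH} in dimensions $3\le d\le6$. They obtained a discrete list of rates for radial solutions by matched asymptotics, and for $d=3,4$ it is the list in Corollary~\ref{cor}. Rigorous examples are due to Schweyer \cite{Sc}, to del Pino, Musso, Wei and their collaborators \cite{dP3,dP4,dP5}, and to Harada \cite{Ha5,Ha6}. The converse problem is to show that an arbitrary solution must select a rate from the list.

In high dimensions the answer is a nonexistence theorem. For $d\ge7$, Type II blow-up was excluded near the ground state by Collot, Merle and Rapha\"el \cite{CMR}, for nonnegative solutions by Wang and Wei \cite{WW}, and in general by Miura, Takahashi and Zhou \cite{MTZ}. The last paper also shows that $\dot H^1$-bounded solutions are global when $d\ge6$. Kim and Merle \cite{KM1,KM2} classified multi-bubble dynamics for $d\ge7$, fully in the radial case and under further hypotheses without symmetry. See Jeong and Kim \cite{JK} for radial solutions in $d=6$.

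In low dimensions, where blow-up with bounded energy does occur, much less is known. T.~Kim \cite{Ki} has excluded radial bubble trees. The classifications of Type II rates that we know of, such as Mizoguchi's \cite{Mi} for large supercritical powers, use radial symmetry. For the related harmonic map flow, the recent works \cite{HLS,RWW} give bounds on the scale, or continuity of the body map, for special classes of singularities without symmetry. To our knowledge, Theorem~\ref{main} is the first classification of Type II rates for \eqref{NLH} outside a symmetry class.

\subsection{Proof Sketch}
Without symmetry, the radiation near the singular point can exceed the field of the bubble by an arbitrarily large power of $T-t$. It must be removed, order by order, before the rate becomes visible.

We subtract a polynomial approximate solution that vanishes at the singular point, and we work in self-similar variables. An energy identity relative to this polynomial, together with an elliptic estimate, controls the remainder by finitely many spectral coefficients (Section~\ref{sec3}). For $d=4$ these are Hermite coefficients. For $d=3$ the bubble acts as a resonant point interaction, and the radial eigenfunctions have a $1/|y|$ singularity. At each degree, the nonradial coefficients can be absorbed into the polynomial. The first radial coefficient that survives determines $k$ (Section~\ref{sec4}).

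This process might never stop, and then the bubble would collapse faster than every power. Backward uniqueness does not apply directly, because there is no evident smooth solution that agrees with $u$ to infinite order. Instead we write the regular part of $u$ as a series of terms that are holomorphic in time and are driven by the bubble. All its Taylor coefficients at the singular point must vanish. But the bubble is a \emph{positive} source, so the high coefficients cannot cancel (Section~\ref{sec5}).

Several tools are borrowed. Spectral analysis in self-similar variables goes back to \cite{GK,FK}, and coercivity estimates like Lemma~\ref{coer} are used in \cite{RS,Sc,CMR}. The link between zero-energy resonances and point interactions is classical \cite{AH}. The positivity argument is in the spirit of Pringsheim's theorem on power series with positive coefficients. The bound \eqref{dyson} uses a device of Journ\'e, Soffer and Sogge \cite{JSS}.

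\subsection{Notation and Conventions}
From now on $d\in\{3,4\}$, so that $p\in\{5,3\}$, and $f(u)=u^p$.
\begin{itemize}
\item $B_R=B(0,R)$. The function $\chi$ is a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. We write $\Lambda=y\cdot\nabla+m$ and $\la y\ra=(1+|y|^2)^{1/2}$.
\item $\rho(y)=e^{-|y|^2/4}$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\rho\ud y)$.
\item Degrees of polynomials in $(x,t)$ are parabolic: $x_i$ counts once and $t$ twice.
\item $\theta>0$ is a small constant that may decrease from line to line. Implicit constants may depend on $u$, and on the polynomial $P$ fixed in Section~\ref{sec3}.
\end{itemize}

\section{Preliminaries}

\subsection{Properties of the ground state}
Let $\Xi_0=\chi\Lambda W$ and $\Xi_i=\chi\partial_iW$ for $1\le i\le d$. Let $V(x)=\la x\ra^{-2}$ if $d=3$, and $V(x)=\la x\ra^{-2}/\log(2+|x|)$ if $d=4$.

\begin{lem}[Coercivity]\label{coer}
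Every compactly supported $\eta\in H^2(\R^d)$ satisfies
\[
\|V\eta\|_{L^2}\lesssim\|\Delta\eta+f'(W)\eta\|_{L^2}+\sum_i\Big|\int\eta\,\Xi_i\Big|.
\]
\end{lem}

\begin{proof}
Hardy's inequality for $\nabla\eta$, followed by the exterior Hardy inequality (logarithmic if $d=4$), gives
\[
\|V\eta\|_{L^2}\lesssim\|\Delta\eta\|_{L^2}+\|\eta\|_{L^2(B_1)}.
\]
Since $f'(W)=o(V)$ at infinity, failure of the lemma would produce, by compactness, a nonzero $\eta$ with $V\eta\in L^2$, $\Delta\eta+f'(W)\eta=0$ and $\int\eta\,\Xi_i=0$ for all $i$. Expand $\eta$ in spherical harmonics. In degrees $0$ and $1$ the regular solutions are $\Lambda W$ and $\partial_iW$, which the orthogonality conditions exclude. In degree $l\ge2$ there is no decaying solution, because $W$ is nondegenerate \cite{BE}. The regular solution therefore grows like $|x|^l$, which is incompatible with $V\eta\in L^2$.
\end{proof}

\subsection{Bubbling and modulation}
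We use the following result, which is contained in Theorem~1.1, the local theory of Section~2, and Lemmas~3.1 and~3.2 of \cite{Ar}.

\begin{thm}[Aryan]\label{aryan}
Let $u$ be an $\dot H^1$-bounded solution of \eqref{NLH} with $T<\infty$. Then $\partial_tu\in C((0,T);H^1)\cap L^2((0,T)\times\R^d)$, and $u(t)\rightharpoonup u^*$ in $\dot H^1$. There is a finite set $\mathcal S\ne\emptyset$ such that every sequence $t_n\to T$ has a subsequence along which
\[
u(t_n)=u^*+\sum_{j=1}^JW_j[a^j_n,\lam^j_n]+o_{\dot H^1}(1).
\]
Here the $W_j$ are nonzero stationary solutions, $\operatorname{dist}(a_n^j,\mathcal S)+\lam_n^j=o(\sqrt{T-t_n})$, and each point of $\mathcal S$ is the limit of some $a^j_n$. Moreover,
\[
E(u(t_n))\to E(u^*)+\sum_jE(W_j),\qquad\|\nabla u(t_n)\|_{L^2}^2\to\|\nabla u^*\|_{L^2}^2+\sum_j\|\nabla W_j\|_{L^2}^2.
\]
\end{thm}

Until Section~\ref{sec6}, $u$ is as in Theorem~\ref{main}. A sign-changing stationary solution has energy at least $2E(W)$. Hence \eqref{loss} forces $J=1$, $W_1=\pm W$ up to rescaling, and $\#\mathcal S=1$. The two families $\pm W[a,\lam]$ are at positive distance in $\dot H^1$, so by continuity the sign does not depend on the sequence. We normalize so that the sign is $+$, $\mathcal S=\{0\}$ and $T=0$, and we write $\tau=-t$.

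\begin{lem}[Modulation]\label{mod}
For $t$ near $0$ there are $C^1$ parameters $a(t)$, $\lam(t)$ such that $\cW(t)=W[a(t),\lam(t)]$ and $g=u-\cW$ satisfy:
\begin{enumerate}
\item[(i)] $g(t)\to u^*$ in $\dot H^1$, and $|a|+\lam=o(\sqrt\tau)$;
\item[(ii)] $\int g(t,a+\lam z)\,\Xi_i(z)\ud z=0$ for $0\le i\le d$;
\item[(iii)] $|\dot a|+|\dot\lam|\lesssim\|\partial_tu\|_{L^2(B(a,2\lam))}$;
\item[(iv)] $\sup_x\min\{\lam+|x-a|,\sqrt\tau\}^m|g(t,x)|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
At the scale of the bubble, $u^*$ tends to zero in $L^{p+1}_{\rm loc}$. The implicit function theorem therefore gives (i) and (ii), and (iii) follows by differentiating (ii).

For (iv), take any $(t_n,x_n)$ with $t_n\to0$. Rescale around this point by the minimum that appears in (iv), and consider the cylinder $[-1,0]\times B_{1/4}$. By (iii) and $\partial_tu\in L^2$, the rescaled $a$ and $\lam$ are asymptotically constant in time. So the rescaled $\cW$ is bounded and Lipschitz in space on the cylinder. By (i), the rescaled $g$ tends to zero in $L^\infty_tL^{p+1}_x$ there. Thus the potential $u^{p-1}$ is uniformly small in $L^\infty_tL^{d/2}_x$ on small balls. Testing with powers of $u$ gives a local $L^\infty_tL^q_x$ bound for some $q>p+1$, and parabolic regularity then gives a uniform H\"older bound. Hence the rescaled $g$ tends to zero at the origin.
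\end{proof}

\subsection{Self-similar variables}
Set $s=-\log\tau$ and $w(s,y)=\tau^{m/2}u(t,\sqrt\tau y)$, and let
\[
b=a/\sqrt\tau,\qquad\mu=\lam/\sqrt\tau,\qquad U=W[b,\mu],\qquad r=|y-b|.
\]
Then $w_s=-\cL w+f(w)$, where $\cL=-\Delta+\frac12\Lambda$ is positive and self-adjoint on $L^2(\rho\ud y)$ with compact resolvent. We have $\cL U=f(U)+\frac12\Lambda U$ and $\|\Lambda U\|\lesssim\|U\|+|b|$. Also $\|U\|\simeq\mu^{1/2}$ if $d=3$, and $\|U\|\simeq\mu|\log\mu|^{1/2}$ if $d=4$. By Lemma~\ref{mod}, as $s\to\infty$,
\begin{equation}\label{small}
\sup_y\min\{\mu+r,1\}^m|w-U|+\|w-U\|_{H^1(B_2)}+\|w\|+\|\Lambda w\|\to0 .
\end{equation}

Put $\ga_j=(j+m)/2$. We fix an orthogonal basis of $L^2(\rho\ud y)$, whose elements we call \emph{modes}.
\begin{itemize}
\item The nonradial modes of degree $j\ge1$ are of the form $\psi(y)=\Pi(y,-1)$, where $\Pi(x,t)$ is a homogeneous caloric polynomial of degree $j$ with zero spherical means. They satisfy $\cL\psi=\ga_j\psi$, and $\Pi(0,t)\equiv0$.
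\item If $d=4$, the radial mode of degree $j=2k-2$, $k\ge1$, is the Laguerre polynomial $\psi=k^{-1}L^{(1)}_{k-1}(|y|^2/4)$. It satisfies $\cL\psi=\ga_j\psi$ and
\begin{equation}\label{lag}
\psi(0)=1,\qquad\|\psi\|^2=16\pi^2/k,\qquad\la\psi,|y|^{-2}\ra=4\pi^2/k.
\end{equation}
The last identity follows from $\cL|y|^{-2}=-\frac12|y|^{-2}+4\pi^2\delta_0$.
\item If $d=3$, the radial mode of degree $j=2k-1$, $k\ge0$, is $\psi=\mathrm H_{2k}(|y|)/|y|$. Here $\mathrm H_{2k}$ is the Hermite polynomial of degree $2k$ for the weight $e^{-x^2/4}$ on $\R$, normalized by $\mathrm H_{2k}(0)=1$. It satisfies $\cL\psi=\ga_j\psi+4\pi\delta_0$. The lowest of these modes is $1/|y|$, with $\ga_{-1}=-\frac14$.
\end{itemize}
For a mode $\psi$ of degree $j$ we also write $\ga_\psi=\ga_j$.

\section{Analysis of the Remainder Term}\label{sec3}

\begin{defn}
A \emph{background of order} $n\ge0$ is a polynomial $P(x,t)$ with $P(0,t)\equiv0$ such that all monomials of $\partial_tP-\Delta P-P^p$ have degree at least $n+2$.
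\end{defn}

The zero polynomial is a background of every order. Fix a background $P$ of order $n$. Let $h(s,y)=\tau^{m/2}(\chi P)(\sqrt\tau y,t)$ and $\mathfrak r=f(h)-h_s-\cL h$. Then
\begin{equation}\label{h}
\begin{gathered}
|h|+|h_s|\lesssim e^{-ms/2}\min\{1,|y|\},\qquad|\nabla h|\lesssim e^{-ms/2},\\
|\mathfrak r|\lesssim e^{-s-\ga_{n+2}s}\la y\ra^{n+2}.
\end{gathered}
\end{equation}
Define $\phi=w-h$, $\ve=\phi-U$ and $\eta=\ve+h(s,b)$. These satisfy
\begin{equation}\label{eq}
\begin{gathered}
\phi_s=-\cL\ve-\tfrac12\Lambda U+f'(U)\eta+G,\\
G=f(w)-f(U)-f(h)-f'(U)\eta+\mathfrak r.
\end{gathered}
\end{equation}
We measure the solution by
\[
N=\|\ve\|+\|U\|+|b|+e^{-\ga_{n+2}s},\qquad\cN=N+\|\phi_s\|.
\]
Note that $\mu\le\mu^m\lesssim N$. Since $\int\|w_s+\frac12\Lambda w\|_{L^2}^2\ud s=\int\|\partial_tu\|_{L^2}^2\ud t$, \eqref{small} gives
\begin{equation}\label{N0}
\|\cN\|_{L^2(s,s+1)}\to0.
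\end{equation}
We call a function of $s$ \emph{negligible}, and denote it by $\cR$, if $|\cR|\lesssim\cN(\cN^\theta+\cN+e^{-\theta s})$. By \eqref{N0},
\begin{equation}\label{negl}
\|\cR\|_{L^1(s,s+1)}\le o(1)\|\cN\|_{L^2(s,s+1)}.
\end{equation}

\subsection{Estimates at fixed time}
Let $V_\mu(y)=\mu^{-2}V((y-b)/\mu)$.

\begin{lem}\label{ell}
For large $s$,
\begin{equation}\label{X}
\|\cL\ve\|+\|\ve\|_{H^2(B_2)}+\|V_\mu\eta\|_{L^2(B_1)}+|b_s|+|\mu_s|\lesssim\cN,
\end{equation}
\begin{equation}\label{Gin}
\|G\|_{L^2(B_1)}\lesssim(\cN+e^{-\theta s})\cN,\qquad\|f'(U)\eta\|_{L^{5/3}(B_1)}\lesssim\mu^\theta\cN.
\end{equation}
Moreover, $\int_{|y|>1}(|G|+|f'(U)\eta|)\la y\ra^l\rho$ is negligible for each $l$.
\end{lem}

\begin{proof}
Write $w=U+\eta+\tilde h$, where $\tilde h=h-h(s,b)=O(e^{-\theta s}r)$. Then $G-\mathfrak r$ equals
\[
\big[f(U+\eta)-f(U)-f'(U)\eta\big]+\big[f(w)-f(U+\eta)-f(\tilde h)\big]+\big[f(\tilde h)-f(h)\big].
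\]
On $B_1$ we have $U+|\eta|\lesssim(\mu+r)^{-m}$, and therefore
\begin{equation}\label{Gpt}
\begin{gathered}
|G|\lesssim(\mu+r)^{m-2}\eta^2+G_1,\\
G_1=e^{-\theta s}\big(rU^{p-1}+rU+(\mu+r)^{m-1}|\eta|+N\big).
\end{gathered}
\end{equation}
The term $G_1$ can be omitted if $P=0$. On $\{|y|\ge1\}$ we have $\ve=o(1)$ and $U\lesssim\mu^m$, so
\begin{equation}\label{Gout}
|G|+|f'(U)\eta|\lesssim|\ve|^p+(\mu^m+e^{-\theta s})\big(|\ve|+N\la y\ra^{n+2}\big).
\end{equation}

Let $X=\|\cL\ve\|+\|V_\mu\eta\|_{L^2(B_1)}+N$. It controls the $H^2(B_2)$ norms of $\ve$ and $\eta$, and $\|\nabla\ve\|^2\lesssim NX$. Clearly $\|G_1\|_{L^2(B_1)}\lesssim e^{-\theta s}X$. The $L^2(B_1)$ norm of the first term in \eqref{Gpt} is at most
\[
\begin{cases}
\|(\mu+r)^{1/2}\eta\|_{L^\infty(B_1)}\|V_\mu\eta\|_{L^2(B_1)}&\text{if }d=3,\\
C\|\eta^2\|_{H^1(B_1)}\lesssim\|\eta\|_{H^1(B_1)}\|\eta\|_{H^2(B_1)}&\text{if }d=4.
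\end{cases}
\]
In both cases it is $O(X^2)$, and it is also $o(X)$ by \eqref{small}. Together with \eqref{Gout} this gives $\|G\|=o(X)$.

Equation \eqref{eq} now gives $\|\cL\ve\|\lesssim\cN+\|V_\mu\eta\|_{L^2(B_1)}+o(X)$. It can also be written as
\begin{equation}\label{eq2}
\Delta\eta+f'(U)\eta=\phi_s+\tfrac12\Lambda\phi-G.
\end{equation}
Apply Lemma~\ref{coer}, rescaled, to $\chi\eta$. By Lemma~\ref{mod}(ii), the orthogonality terms come only from $\tilde h$. They are at most $C\mu^{-2-d/2}\int_{r<2\mu}|\tilde h|\lesssim\mu^m$. Hence
\[
\|V_\mu\eta\|_{L^2(B_1)}\lesssim\cN+(NX)^{1/2}+o(X).
\]
It follows that $X\lesssim\cN$. By Lemma~\ref{mod}(iii),
\[
|b_s-\tfrac b2|+|\mu_s-\tfrac\mu2|\lesssim\|w_s+\tfrac12\Lambda w\|_{L^2(r<2\mu)}\lesssim\|\phi_s\|+|b|+\mu.
\]
This proves \eqref{X} and the first bound in \eqref{Gin}. The second bound follows from $\|f'(U)/V_\mu\|_{L^{10}}\lesssim\mu^{d/10}$. The last assertion follows from \eqref{Gout}, since $|\ve|\le1$ gives $\int_{|y|>1}|\ve|^p\la y\ra^l\rho\lesssim\|\ve\|^{3/2}$.
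\end{proof}

\subsection{Evolution of the modes and of the parameters}
Set $c_\psi=\la\phi,\psi\ra$.

\begin{lem}\label{modes}
For every mode $\psi$,
\[
c_\psi'=-\ga_\psi c_\psi+\cR\quad(d=3),\qquad c_\psi'=-\ga_\psi c_\psi+32\pi^2\psi(0)\mu+\cR\quad(d=4).
\]
\end{lem}

\begin{proof}
Every mode lies in $L^{5/2}(B_1)$, so $\la f'(U)\eta+G,\psi\ra$ is negligible by Lemma~\ref{ell}. If $d=4$, we use $\phi_s=-\cL\phi+U^3+f'(U)\eta+G$ and
\[
\la U^3,\psi\ra=32\pi^2\psi(0)\mu+O(\mu(\mu+|b|)).
\]

Let $d=3$. Then $\la\cL\ve,\psi\ra=\ga_\psi\la\ve,\psi\ra+O(|\ve(0)|)$. By \eqref{X}, the mean of $|\eta|$ over $B(b,\mu)$ is $O(\mu^{1/2}\cN)$, and the $C^{1/2}(B_1)$ norm of $\eta$ is $O(\cN)$. Thus $|\eta(0)|\lesssim(\mu+|b|)^{1/2}\cN$, and $\ve(0)=\eta(0)-h(s,b)$ is negligible. We obtain
\[
c_\psi'=-\ga_\psi c_\psi+\la\ga_\psi U-\tfrac12\Lambda U,\psi\ra+\cR.
\]
Replace $U$ by $U_\infty=\sqrt{3\mu}/|y|$. Treating $|y|\le2(\mu+|b|)$ and its complement separately, we see that the error is $O(\mu^{1/2}(\mu+|b|)^{1/2})$, which is negligible. The resulting term is $(\ga_\psi+\frac14)\la U_\infty,\psi\ra$. It vanishes because $1/|y|$ is itself a mode, with $\ga_{-1}=-\frac14$.
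\end{proof}

\begin{lem}[Translation]\label{trans}
There is a function $\tilde b(s)$ with $|\tilde b-b|\lesssim\mu^\theta\min\{1,\cN\}$ and
\[
|\tilde b'-\tfrac12\tilde b|\lesssim\mu^\theta(\cN+\cN^2)+e^{-\theta s}\cN.
\]
The last term can be omitted if $P=0$.
\end{lem}

\begin{proof}
Let $R=\mu^{3/4}$ and $Y=\chi((y-b)/R)\nabla U$. Integrate \eqref{eq2} against $Y$ with respect to Lebesgue measure. Since $\nabla U$ is in the kernel of $\Delta+f'(U)$, only a commutator remains on the left side. By \eqref{X} it is $O((\mu/R)^m|\log\mu|\,\cN)$. By \eqref{Gpt} and $|\nabla U|\lesssim\mu^m(\mu+r)^{-2m-1}$,
\[
\int|G||Y|\lesssim\mu^m|\log\mu|^2\cN^2+\|G_1\|_{L^2(B_1)}.
\]
Next, $U_s+\frac12\Lambda U=-(b_s-\frac b2)\cdot\nabla U+(\mu_s-\frac\mu2)\partial_\mu U$. By parity its integral against $Y$ is $-(c_*+O(\mu^\theta))(b_s-\frac b2)$, where $c_*=\frac1d\|\nabla W\|_{L^2}^2$.

It remains to treat $\ve_s+\frac12\Lambda\ve$. We have
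\[
|Y_s|\lesssim\cN\mu^{m-1}(\mu+r)^{1-d}\mathbf 1_{r\le2R}.
\]
Also $H^2(B_1)$ embeds in $L^{8d}(B_1)$ and in $W^{1,4}(B_1)$. Hence
\begin{gather*}
\int|\ve||Y_s|\lesssim\mu^{m-1}R^{7/8}\cN^2\lesssim\mu^\theta\cN^2,\qquad\int|\Lambda\ve||Y|\lesssim\mu^\theta\cN,\\
\int|\ve||Y|\lesssim R\|\ve\|_{H^1(B_1)}.
\end{gather*}
So we can take $\tilde b=b-c_*^{-1}\int\ve Y$.
\end{proof}

When $d=4$ we also need an equation for the scale. Define
\[
Z=Z_{\mu,b}=\tfrac18\partial_\mu U=\frac{r^2-8\mu^2}{(r^2+8\mu^2)^2},\qquad\Theta=8\int_0^\mu\|Z_{\mu',b}\|^2\ud\mu'.
\]
Since $\|Z\|^2=2\pi^2\rho(b)|\log\mu|+O(1)$, we have
\begin{equation}\label{Theta}
\Theta=16\pi^2\rho(b)\,\mu|\log\mu|+O(\mu)=8\mu\|Z\|^2+O(\mu).
\end{equation}

\begin{lem}[Scaling]\label{scal}
If $d=4$, then $A=\Theta+\la\ve,Z\ra$ satisfies
\[
|A(s)|\lesssim\int_s^\infty e^{-(s'-s)/2}(\mu+|\cR|)\ud s'.
\]
\end{lem}

\begin{proof}
We pair \eqref{eq} with $Z$, using the following facts:
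\begin{itemize}
\item $|\partial_\mu Z|+|\nabla Z|\lesssim(\mu+r)^{-3}$ and $\int(|\ve|+|\eta|)(\mu+r)^{-3}\rho\lesssim\cN$;
\item $|\nabla_b\Theta|+|\la\nabla U,Z\ra|\lesssim\mu|\log\mu|$, where the second term is estimated by subtracting $\rho(b)$ from $\rho$ and using parity;
\item $\Lambda U=b\cdot\nabla U-8\mu Z$ and $\Lambda Z=-Z-\mu\partial_\mu Z+b\cdot\nabla Z$.
\end{itemize}
They give $\la\phi_s,Z\ra=A'+\cR$ and $-\frac12\la\Lambda U,Z\ra=\frac12\Theta+O(\mu)+\cR$. Since $\Delta Z+f'(U)Z=0$ and $h(s,b)$ is negligible, they also give
\[
\la-\cL\ve+f'(U)\eta,Z\ra=-\tfrac12\la\eta,\Lambda Z\ra+\cR=\tfrac12\la\ve,Z\ra+\cR.
\]
Finally, $\int_{B_1}\eta^2(\mu+r)^{-3}\lesssim\cN^2$ and $\int_{B_1}G_1|Z|\lesssim e^{-\theta s}\cN$, so $\la G,Z\ra$ is negligible. Thus $A'=\frac12A+O(\mu)+\cR$. By \eqref{N0}, $A$ is bounded along a sequence $s\to\infty$, and we may integrate from infinity.
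\end{proof}

\subsection{The weighted estimate}

\begin{prop}\label{wt}
Let $-\frac14<\ga_-<\ga_+<\ga_{n+2}$, where neither $\ga_-$ nor $\ga_+$ is of the form $\ga_\psi$. There are $s_0$ and $C$ with the following property. If $\omega>0$ is locally Lipschitz, $\ga_-\le\omega'/\omega\le\ga_+$ and $\omega\cN\in L^2(s_0,\infty)$, then
\[
\|\omega\cN\|_{L^2(s_0,\infty)}\le C\omega(s_0)+C\sum_{\ga_-<\ga_\psi<\ga_+}\|\omega c_\psi\|_{L^2(s_0,\infty)}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the relative energy.} Let $F(u)=u^{p+1}/(p+1)$ and
\[
\cE=\tfrac12\la\cL\phi,\phi\ra-\int\big[F(h+\phi)-F(h)-f(h)\phi\big]\rho-E(W).
\]
We claim that
\begin{equation}\label{en}
\cE'=-\|\phi_s\|^2+O(e^{-\theta s}\cN^2),\qquad|\cE|\lesssim N\cN.
\end{equation}
Indeed,
\[
\cE'=-\|\phi_s\|^2+\la\mathfrak r,\phi_s\ra-\la f(h+\phi)-f(h)-f'(h)\phi,h_s\ra.
\]
The first claim follows from \eqref{h}, since $\int U^p|y|\lesssim\mu^m(\mu+|b|)\lesssim N^2$ and $\int|\ve|^p\rho\lesssim\cN^2$.

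For the second claim, insert $\phi=U+\ve$. The terms involving only $U$ contribute
\[
O\Big(\|U\|^2+\int(|\nabla U|^2+U^{p+1})\min\{1,|y|^2\}\Big)=O(N^2).
\]
The terms $\pm\la f(U),\ve\ra$ cancel, and $\frac12\la\Lambda U+\cL\ve,\ve\ra=O(N\cN)$. By Young's inequality the remaining monomials are bounded by a multiple of
\[
U^p|h|+U^2|h|^{p-1}+(U^{p-1}+|h|^{p-1}+|\ve|^{p-1})\ve^2.
\]
The integral of this against $\rho$ is $O(N^2+\|\nabla\ve\|^2)=O(N\cN)$. This proves \eqref{en}.

Multiply the first identity in \eqref{en} by $\omega^2$ and integrate by parts. For large $s_0$ we obtain
\begin{equation}\label{cacc}
\|\omega\cN\|_{L^2}\le C_{s_0}\omega(s_0)+C_1\|\omega N\|_{L^2},
\end{equation}
where $C_1$ does not depend on $s_0$.

\emph{Step 2: reduction to finitely many modes.} For each $\delta>0$ there are a finite set of modes and a constant $C_\delta$ such that, for large $s$,
\begin{align*}
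\|\ve\|+\|U\|&\le C_\delta\sum|c_\psi|+\delta\cN&&(d=3),\\
\|\ve\|&\le C_\delta\sum|c_\psi|+\|U\|+\delta\cN&&(d=4).
\end{align*}
For $d=4$ this follows from \eqref{X} and the spectral theorem. Suppose it fails for $d=3$. Then there is a sequence $s\to\infty$ along which $\ve/\cN\to\ve_\infty\in H^2_{\rm loc}$ and $U/\cN\to\alpha/|y|$, strongly in $L^2(\rho\ud y)$. The two limits are not both zero, and their sum is orthogonal to every mode. This is impossible because $1/|y|\notin H^2_{\rm loc}$. We fix $\delta=1/(4C_1)$.

\emph{Step 3.} Integrate the equation of Lemma~\ref{modes} forward from $s_0$ if $\ga_\psi>\ga_+$, and backward from infinity if $\ga_\psi<\ga_-$. When $d=4$ we have $\mu=o(\cN)$. So \eqref{negl} and Young's inequality give
\[
\|\omega c_\psi\|_{L^2}\le C_{s_0}\omega(s_0)+o(1)\|\omega\cN\|_{L^2}
\]
for these modes, where $o(1)\to0$ as $s_0\to\infty$. In the same way Lemma~\ref{trans} gives $\|\omega b\|_{L^2}\le o(1)\|\omega\cN\|_{L^2}$.

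If $d=4$, then $|\la\ve,Z\ra|\lesssim\cN$, and Lemma~\ref{scal} gives $\|\omega\Theta\|_{L^2}\lesssim\|\omega\cN\|_{L^2}$. Since $\|U\|=o(\Theta)$, the weighted norm of $\|U\|$ is $o(1)\|\omega\cN\|_{L^2}$ too. Insert these bounds into \eqref{cacc} and take $s_0$ large.
\end{proof}

\subsection{A bound that holds at every time}
The quantity $\cN$ is controlled only in $L^2$ in time. The next lemma will turn this into pointwise information on $\mu$. Fix a radial $\zeta\in C_c^\infty(\{\frac14<|y|<\frac12\})$ with $\int\zeta|y|^{2-d}=1$, and set
\[
e_\ell(s)=\ell^{-2}\int\ve\,\zeta\Big(\frac{y-b}\ell\Big)\ud y,\qquad\bar\mu(s)=\sup_{s'\ge s}\mu(s').
\]

\begin{lem}\label{ptw}
Uniformly in $0<\ell\le1$,
\[
|e_\ell(s)|\le C\ell^{1/4}\|\cN\|_{L^2(s,\infty)}+o(1)\min\{\ell,\bar\mu(s)\}^m.
\]
\end{lem}

\begin{proof}
By \eqref{small}, $|e_\ell|\le o(1)\ell^m$. This settles the case $\ell\le\bar\mu(s)$.

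Let $\ell\ge\bar\mu(s)$. On $[s,\infty)$ consider
\[
D=e_\ell-e_{\ell/2}=\ell^{-2}\int(\phi-U)\,\tilde\zeta\Big(\frac{y-b}\ell\Big)\ud y,\qquad\tilde\zeta=\zeta-4\zeta(2\,\cdot).
\]
By \eqref{X}, $|D|\lesssim\ell\cN$. The part of $D$ involving $\phi$ has derivative $O(\ell^{m-1}(\|\phi_s\|+|b_s|))$, since $\phi$ is bounded in $L^{p+1}(B_1)$. The part involving $U$ has the form $\ell^m\varphi(\mu/\ell)$. Here $\varphi\in C^1([0,1])$, because $\int\tilde\zeta|y|^{2-d}=0$ gives $\varphi(z)=O(z^{m+2})$. Thus $|D'|\lesssim\ell^{m-1}\cN$, and
\[
D(s)^2\le2\|D\|_{L^2}\|D'\|_{L^2}\lesssim\ell^m\|\cN\|^2_{L^2(s,\infty)}.
\]
Now sum over dyadic scales down to $\bar\mu(s)$.
\end{proof}

\section{Quantization of the Rate}\label{sec4}

Let $(\mathrm A_n)$ be the following statement: there is a background of order $n$ for which $e^{\ga s}\cN$ is square integrable near infinity for every $\ga<\ga_n$. By \eqref{X} and the Sobolev inequality in $s$, it implies
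\begin{equation}\label{decay}
\mu+|b|+\|\phi\|\lesssim e^{-\ga s}\qquad\text{for every }\ga<\ga_n.
\end{equation}

\begin{prop}\label{dich}
Either $\lam(t)/\lam_k(\tau)$ has a finite positive limit for some $k\ge1$, or $(\mathrm A_n)$ holds for every $n$.
\end{prop}

The proof occupies this section. We use the following consequence of Proposition~\ref{wt}. Suppose $e^{\ga's}\cN\in L^2$, where $-\frac14<\ga'<\ga<\ga_{n+2}$ and $[\ga',\ga]$ contains no $\ga_\psi$. Then $e^{\ga s}\cN\in L^2$. To see this, take $\omega(s)=e^{\ga\min\{s,S\}+\ga'(s-S)_+}$ and let $S\to\infty$. With $P=0$ and $\ga'=-\frac18$, this and \eqref{N0} prove $(\mathrm A_0)$.

\subsection{The inductive step}
Assume $(\mathrm A_n)$. Since $\ga_n>0$, there is $\delta>0$ such that the negligible terms satisfy $e^{(\ga_n+\delta)s}\cR\in L^1$. By Lemma~\ref{modes}, $e^{\ga_ns}c_\psi$ converges for each nonradial mode of degree $n$. Add to $P$ the caloric polynomial of degree $n$ with zero spherical means that cancels these limits. The result is again a background of order $n$.

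The heat operator maps the homogeneous polynomials of degree $n+4$ that vanish on $\{x=0\}$ onto those of degree $n+2$. Indeed, it is onto without the constraint, and the constraint can be met by subtracting a radial caloric polynomial. So, after adding a term of degree $n+4$, we may assume that $P$ has order $n+1$.

These changes alter $\phi$ and $\phi_s$ by $O(e^{-\ga_ns})$ in norm, so the bound in $(\mathrm A_n)$ persists. After decreasing $\delta$ if necessary, we now have
\begin{equation}\label{nonrad}
c_\psi=O(e^{-(\ga_n+\delta)s})\quad\text{for the nonradial modes of degree }n.
\end{equation}

From here on $\ga=\ga_n$, and $\psi$ denotes the radial mode of degree $n$. Put $\beta=e^{\ga s}c_\psi/\|\psi\|^2$, with $\beta=0$ if there is no such mode. Fix $0<\sigma<\min\{\delta,\frac18\}$ and apply Proposition~\ref{wt} with $\omega(s')=e^{\ga s'-\sigma|s'-s|}$. This gives
\begin{equation}\label{nu}
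e^{\ga s}\|\cN\|_{L^2(s,s+1)}\lesssim e^{-\sigma s}+\|e^{-\sigma|\cdot-s|}\beta\|_{L^2(s_0,\infty)}.
\end{equation}
Suppose that $\beta$ decays exponentially. Then $e^{\ga's}\cN\in L^2$ for some $\ga'>\ga_n$, hence for all $\ga'<\ga_{n+1}$, and $(\mathrm A_{n+1})$ holds. It remains to show that the first alternative of Proposition~\ref{dich} holds when $\beta$ does not decay exponentially.

\subsection{Dimension three}
Here $n=2k-1$ with $k\ge1$, and $\ga=k-\frac14$. By Lemma~\ref{modes}, $\beta$ converges exponentially fast to a limit $\beta_\infty$, so $\beta_\infty\ne0$. By \eqref{nu}, $\|\cN\|_{L^2(s,\infty)}\lesssim e^{-\ga s}$, and hence $e^{\ga s}\phi$ is bounded in $L^2(\rho\ud y)$. By Lemma~\ref{modes} and \eqref{nonrad}, all its other coefficients tend to zero. Thus $e^{\ga s}\phi\rightharpoonup\beta_\infty\psi$.

Test this against $\ell^{-2}\zeta((y-b)/\ell)$ with $\ell$ fixed, and use Lemma~\ref{ptw}. We find
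\[
\sqrt{3\mu}=\big(\beta_\infty+O(\ell^{1/4})+o(1)\big)e^{-\ga s}+o(\bar\mu^{1/2}).
\]
Taking the supremum over later times gives $\bar\mu^{1/2}\lesssim e^{-\ga s}$. Letting $s\to\infty$ and then $\ell\to0$, we get $e^{2\ga s}\mu\to\beta_\infty^2/3$. Therefore $\lam=\sqrt\tau\,\mu\sim\frac13\beta_\infty^2\tau^{2k}$.

\subsection{Dimension four}
Here $n=2k-2$ with $k\ge1$, and $\ga=k-\frac12$. By Lemma~\ref{modes} and \eqref{lag},
\begin{equation}\label{beta}
\beta'=2k\,e^{\ga s}\mu+e^{\ga s}\cR.
\end{equation}
By \eqref{decay}, $|\log\mu|\gtrsim s$, so $\mu\lesssim s^{-1/2}\cN$.

\emph{Step 1: $\beta$ varies slowly.} Let
\[
M(s)=e^{-\sigma s/2}+\sup_{s'\ge s_0}e^{-\sigma|s'-s|/2}|\beta(s')|.
\]
The supremum is attained, by \eqref{decay}. By \eqref{nu} and \eqref{beta}, the oscillation of $\beta$ on $[s-1,s+1]$ is $o(M(s))$.

Let $s'$ be a point where the supremum is attained. If $s'$ lies in a fixed bounded interval, or if $|\beta(s')|\le e^{-\sigma s'/2}$, then $M(s)\lesssim e^{-\sigma s/2}$. Otherwise $M(s')\le2|\beta(s')|$, so $\beta=(1+o(1))\beta(s')$ on $[s'-1,s'+1]$, and maximality forces $|s'-s|\le1$. In all cases
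\[
M(s)\lesssim|\beta(s)|+e^{-\sigma s/2}.
\]
Since $\beta$ does not decay exponentially, $|\beta|\ge e^{-\sigma s/2}$ at some arbitrarily large time. By the oscillation bound this inequality persists at all later unit steps. Consequently $M\lesssim|\beta|$, the sign of $\beta$ is eventually constant, and $\beta(s+z)/\beta(s)\to1$ uniformly for $|z|\le1$.

Put $\alpha=|\beta|e^{-\ga s}$. Write $F=O_2(\kappa)$ if $\|F\|_{L^2(s,s+1)}\lesssim\kappa(s)$. Then $\cN=O_2(\alpha)$ and $\|\cR\|_{L^1(s,s+1)}\lesssim e^{-\theta s}\alpha$. Lemma~\ref{scal} gives
\begin{equation}\label{A}
A=O(s^{-1/2}\alpha).
\end{equation}
Hence $\Theta=O_2(\alpha)$, and by \eqref{Theta}
\[
\mu=O_2(\alpha/s),\qquad\|U\|=O_2(s^{-1/2}\alpha).
\]
Now \eqref{beta} gives $\log|\beta|=O(\log s)$, so $|\log\alpha|=\ga s+O(\log s)$.

\emph{Step 2: the other modes.} We claim that
\begin{equation}\label{prof}
\|\phi-\beta e^{-\ga s}\psi\|\lesssim s^{-1/4}\alpha.
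\end{equation}
Modes of degree less than $n$ are $O(s^{-1/2}\alpha)$, by integrating Lemma~\ref{modes} from infinity. The nonradial modes of degree $n$ are covered by \eqref{nonrad}. Let $v^\perp$ denote the projection of $v$ onto the degrees larger than $n$. We have
\[
\tfrac12\tfrac{\mathrm d}{\mathrm ds}\|\phi^\perp\|^2=\la\phi_s,\ve^\perp\ra+O(\|U\|\cN).
\]
Insert \eqref{eq}. An integration by parts gives $|\la\Lambda U,\ve^\perp\ra|\lesssim\|U\|\cN$. By \eqref{Gin} and \eqref{decay}, the contribution of $f'(U)\eta+G$ from $B_1$ is $O(e^{-\theta s}\cN^2)$. Outside $B_1$ we use \eqref{Gout} and the inequality $|\ve|^3\le o(1)|\ve^\perp|+8|\ve-\ve^\perp|^3$. Since $\la\cL\ve^\perp,\ve^\perp\ra\ge(\ga+\frac12)\|\ve^\perp\|^2$, we arrive at
\[
\tfrac{\mathrm d}{\mathrm ds}\|\phi^\perp\|^2\le-2(\ga+\tfrac14)\|\phi^\perp\|^2+C(\|U\|+e^{-\theta s}\cN)\cN.
\]
Gronwall's inequality proves \eqref{prof}.

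\emph{Step 3: the logarithmic correction.} The function $v=\ve-\beta e^{-\ga s}\psi$ has norm $O_2(s^{-1/4}\alpha)$, and its $H^2(B_1)$ norm is $O_2(\alpha)$. By interpolation,
\[
|\la v,Z\ra|\lesssim\|v\|_{L^4(B_1)}+\|v\|=O_2(s^{-1/8}\alpha).
\]
Also $\la\psi,Z\ra=4\pi^2/k+O(e^{-\theta s})$ by \eqref{lag}. So \eqref{Theta} and \eqref{A} give
\[
\mu|\log\mu|=-\frac{\beta e^{-\ga s}}{4k}+O_2(s^{-1/8}\alpha).
\]
In particular $\beta<0$. The function $z|\log z|$ has derivative $\gtrsim s$ on $(0,e^{-\theta s})$. Therefore
\[
\mu=\frac{\alpha}{4k\ga s}+O_2(s^{-9/8}\alpha).
\]
Substituting in \eqref{beta}, we see that $\beta'/\beta+\frac1{(2k-1)s}$ is integrable near infinity. Hence, for some $C>0$,
\begin{equation}\label{alpha}
\alpha\sim Ce^{-\ga s}s^{-1/(2k-1)}.
\end{equation}

\emph{Step 4: pointwise asymptotics.} Fix a small $\ell>0$ and let
\[
\chi_\ell=2\pi^2r^2\int_0^\ell z^{-3}\zeta\Big(\frac{y-b}z\Big)\ud z.
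\]
This function equals $1$ for $r\le\ell/4$ and vanishes for $r\ge\ell/2$. Write $\bar\Theta=\bar\mu|\log\bar\mu|$. By Lemma~\ref{ptw},
\[
\int\ve\chi_\ell r^{-2}=2\pi^2\int_0^\ell e_z\frac{\mathrm dz}z=O(\ell^{1/4}\alpha)+o(\bar\Theta).
\]
We have $|Z\rho-\rho(b)r^{-2}|\lesssim\mu^2r^{-2}(\mu+r)^{-2}+r^{-1}$ on the support of $\chi_\ell$. By \eqref{small} and $\|\ve\|\lesssim\alpha+\|U\|$, the same bound therefore holds for $\la\ve,\chi_\ell Z\ra$. By \eqref{prof} and $\|U\|=o(\bar\Theta)$,
\[
\la\ve,(1-\chi_\ell)Z\ra=-\Big(\frac{4\pi^2}k+O(\ell)+o(1)\Big)\alpha+o(\bar\Theta).
\]
Thus \eqref{A} gives, at every large $s$,
\[
\mu|\log\mu|=\Big(\frac1{4k}+O(\ell^{1/4})+o(1)\Big)\alpha+o(\bar\Theta).
\]
Taking the supremum over later times shows that $\bar\Theta\lesssim\alpha$. Letting $s\to\infty$ and then $\ell\to0$, we get $\mu\sim\alpha/(4k\ga s)$. With \eqref{alpha} this says that $\lam\sim c\,\tau^k|\log\tau|^{-2k/(2k-1)}$. The proof of Proposition~\ref{dich} is complete.\qed

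\section{Exclusion of Collapse to Infinite Order}\label{sec5}

\begin{prop}\label{flat}
The statement $(\mathrm A_n)$ cannot hold for every $n$.
\end{prop}

Assume that it does. By \eqref{decay}, $\lam=O(\tau^M)$ for every $M$. Moreover, for each $n$ there is a polynomial $P_n$ with
\begin{equation}\label{Pn}
P_n(0,t)\equiv0,\qquad\|u(t)-P_n(\cdot,t)\|_{L^2(B_{\sqrt\tau})}\lesssim_n\tau^{n/2}.
\end{equation}
In this section $\ve$ and $\cN$ refer to the background $P=0$.

We will choose a small constant $\kappa$, then a large $K$, and then a small $\delta$. After a parabolic rescaling we may assume that $\lam\le\delta\tau^{20}$ on $[-2,0)$, and that the following quantities are at most $\delta$ there:
\begin{itemize}
\item the supremum in Lemma~\ref{mod}(iv), and $|b|$;
\item $\sup_x\|g(t)\|_{H^1(B(x,1))}$;
\item $\|\partial_tu\|_{L^2((-2,0)\times\R^d)}$, and the norms of $\cN$ in $L^2$ on unit intervals in $s$.
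\end{itemize}

\subsection{A partition of the time interval}
Let $Q(\tau)=\int_{-\tau}^0\lam^m\ud t$. It is positive, and it is $O(\tau^M)$ for every $M$. By Lemma~\ref{mod}(iii), $\lam\ge\lam(t)/2$ on $[t,t+\lam(t)^2]$, so $\lam(t)^{m+2}\lesssim Q(\tau)$. Lemma~\ref{trans} with $P=0$, integrated from infinity, gives $|b|\lesssim\bar\mu^\theta$. Since $\mu\le\lam^{1/2}$, there is $L\ge d$, independent of $\delta$, such that
\begin{equation}\label{ab}
|a(t)|+\lam(t)\lesssim\sqrt\tau\,Q(\tau)^{1/L}.
\end{equation}

Starting from $\tau_0=1$ and $n_0=2$, define
\[
\tau_{i+1}=(1-2^{-n_i})\tau_i,\qquad
n_{i+1}=\begin{cases}n_i+1&\text{if }Q(\tau_{i+1})\le2^{-L(n_i+1)},\\ n_i&\text{otherwise.}\end{cases}
\]
For small $\delta$ we have $Q(\tau_i)\le2^{-Ln_i}$ for all $i$. Also $n_i\to\infty$, since otherwise $\tau_i\to0$ and the first case would occur again. Thus $Q(\tau_i)\to0$, and the positivity of $Q$ forces $\tau_i\to0$. In other words,
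\begin{equation}\label{div}
\sum_i2^{-n_i}=\infty.
\end{equation}
We will contradict this. Put $t_i=-\tau_i$, $I_i=[t_i,t_{i+1})$ and $q_i=\int_{I_i}\lam^m\ud t$. Then $|I_{i+1}|\ge\frac38|I_i|$. Since $|I_i|=2^{-n_i}\tau_i\ge\tau Q(\tau)^{1/L}$ on $I_i$,
\begin{equation}\label{sumq}
\sum_i|I_i|^{-d/2}\tau_i^{-M}q_i\le\int_0^1\tau^{-M-2}Q^{-1/2}\ud Q<\infty\qquad\text{for every }M\ge0.
\end{equation}
For $M=0$ this bound tends to zero with $\delta$.

\subsection{The bubble as a positive source}
Let $\Phi(x,\tau)$ be the heat kernel.

\begin{lem}\label{src}
Let $H$ solve \eqref{NLH} on $I_i$ with $|H|\le\kappa$. Let $\Psi=u-H$, and suppose that $\Psi(t_i)\in L^1$. Put $S=u^p-H^p$ and $\sigma_i=\int_{I_i}\|S\|_{L^1}\ud t$. If $K$ is large and $\delta$ is small, depending on $\kappa$, then
\[
\int_{I_i}\|S-\cW^p\|_{L^1}\ud t\le C\kappa\big(q_i+\sigma_i+\|\Psi(t_i)\|_{L^1}\big).
\]
\end{lem}

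\begin{proof}
We have $\partial_t\Psi-\Delta\Psi=S$ and $|S|\lesssim(u^{p-1}+\kappa)|\Psi|$. Since $u$ is bounded on $I_i$, it follows that $\sigma_i<\infty$. Call a function $\mathcal V\ge0$ \emph{small} if
\[
\sup_{t'\in I_i,\,x'\in\R^d}\int_{t'}^{t_{i+1}}\!\!\int\mathcal V(t,x)\,\Phi(x-x',t-t')\ud x\ud t\le C\kappa.
\]
By Duhamel's formula, a small $\mathcal V$ satisfies
\[
\int_{I_i}\int\mathcal V|\Psi|\le C\kappa\big(\sigma_i+\|\Psi(t_i)\|_{L^1}\big).
\]
The constant $\kappa$ is small in this sense. So is $u^{p-1}\mathbf 1_{|x|\ge\sqrt\tau}$, which is $O(\delta/\tau)$.

On the core $\{|x-a|\le2K\lam\}$, Lemma~\ref{mod}(iv) gives $\int|S-\cW^p|\le C_K\delta\lam^m$. Outside the core, $\int\cW^p\lesssim K^{-2}\lam^m$. It remains to estimate $u^{p-1}|\Psi|$ on the set
\[
\Omega=\{|x-a|>2K\lam,\ |x|<\sqrt\tau\}.
\]

If $d=3$, use $u^4|\Psi|\lesssim\cW^4(\cW+|g|+\kappa)+g^4|\Psi|$. The first term has integral $O((K^{-2}+\delta^{1/2})\lam^{1/2})$ over $\Omega$. For the second, \eqref{X} gives
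\[
\sup_\Omega g^4\lesssim\tau^{-1}\|\ve\|_{H^1(B_1)}^2\|\ve\|_{H^2(B_1)}^2\lesssim\tau^{-1}\cN^2.
\]
The right side has integral $O(\delta^2)$ over $I_i$, so $g^4\mathbf 1_\Omega$ is small.

If $d=4$, let $v=\big(1-\chi(\frac{x-a}{K\lam})\big)u$. By Lemma~\ref{mod}(iii), $\|\partial_tv\|_{L^2}\le C_K\|\partial_tu\|_{L^2}$. Hardy's inequality in time gives
\[
\iint|v(t)-v(t')|^2\Phi\lesssim\int_{t'}^{t_{i+1}}\frac{\|v(t)-v(t')\|_{L^2}^2}{(t-t')^2}\ud t\le C_K\delta^2.
\]
Hardy's inequality in space gives
\begin{align*}
\iint v(t')^2\Phi&\lesssim\int v(t',x)^2\,\frac{e^{-|x-x'|^2/8}}{|x-x'|^2}\ud x\\
&\lesssim\sup_x\|v(t')\|^2_{H^1(B(x,1))}\lesssim K^{-2}+\delta.
\end{align*}
Thus $v^2$ is small, and $v=u$ on $\Omega$.
\end{proof}

\subsection{Holomorphic approximations of the regular part}
Let $\bA$ be the Wiener algebra, with norm $\|v\|_\bA=(2\pi)^{-d}\|\hat v\|_{L^1}\ge\|v\|_{L^\infty}$. The operator $e^{z\Delta}$ is a contraction on $\bA$ for $\operatorname{Re}z\ge0$, and $f$ is a polynomial. So we can solve Duhamel's equation along rays by contraction. Data at time $t_i$ with norm at most $\kappa/2$ generate a solution of \eqref{NLH} that is holomorphic, with values in $\bA$ and norm at most $\kappa$, on the half-disc
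\[
\{\operatorname{Re}z>t_i,\ |z-t_i|<2\}\supset\{|z|<\tau_i\}.
\]

We construct such solutions $H_i$ inductively. Let $H_0(t_0)=(1-\chi)u(t_0)$. Given $H_i$, set
\[
\Psi_i=u(t_i)-H_i(t_i),\qquad J_{i+1}=e^{|I_i|\Delta}\Psi_i,\qquad H_{i+1}(t_{i+1})=H_i(t_{i+1})+J_{i+1}.
\]
On $I_i$ let $S=u^p-H_i^p$, and define $\sigma_i$ as in Lemma~\ref{src}. Put $\sigma_{-1}=\|\Psi_0\|_{L^1}$. Duhamel's formula gives
\begin{equation}\label{J}
\Psi_{i+1}=\int_{I_i}e^{(t_{i+1}-t)\Delta}S(t)\ud t,\qquad J_{i+2}=\int_{I_i}e^{(t_{i+2}-t)\Delta}S(t)\ud t.
\end{equation}
In particular $\|\Psi_i\|_{L^1}\le\sigma_{i-1}$ and $\|J_{i+1}\|_\bA\lesssim|I_i|^{-d/2}\sigma_{i-1}$.

We check that the construction can be continued indefinitely. First, $\sigma_{-1}$ and $\|H_0(t_0)\|_\bA$ tend to zero with $\delta$. For $\sigma_{-1}$ this is clear. On $[-2,-1]\times\{|x|\ge\frac12\}$ the solution $u$ is uniformly small. There $\partial_tu$ solves a linear heat equation with bounded potential and is small in $L^2$, so $\partial_tu(t_0)$ is small in $H^1(|x|>\frac34)$. By \eqref{NLH}, $H_0(t_0)$ is small in $\dot H^3$. It is bounded in $\dot H^1$, so it is small in $\bA$ by interpolation.

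Next, as long as the $H_i$ are defined, Lemma~\ref{src} gives $\sigma_i\le Cq_i+C\kappa\sigma_{i-1}$. For small $\kappa$, and for any weights with $\omega_{i+1}\le10\,\omega_i$, it follows that
\begin{equation}\label{sums}
\sum_{i=i_0}^{i_1}\omega_i\sigma_i\le C\sum_{i=i_0}^{i_1}\omega_iq_i+\omega_{i_0}\sigma_{i_0-1}.
\end{equation}
Take $\omega_i=|I_i|^{-d/2}$ and use \eqref{sumq}. We find that $\sum\|J_i\|_\bA$ tends to zero with $\delta$. Gronwall's inequality then keeps $\|H_i(t_i)\|_\bA\le\kappa/2$, and the induction closes. We also get $\sigma_i\le1$ for all $i$. Taking $\omega_i=|I_i|^{-d/2}\tau_i^{-M}$ for large $i$, we obtain
\begin{equation}\label{flatJ}
\sum_i\tau_i^{-M}\big(\sigma_i+\|J_i\|_\bA\big)<\infty\qquad\text{for every }M.
\end{equation}

For a function $H(z,x)$ holomorphic near $z=0$, write
\[
\mathfrak c_j(H)=\frac{(-1)^j}{j!}\,\partial_z^jH(0,0).
\]

\begin{lem}\label{van}
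For each $j$, $\mathfrak c_j(H_i)\to0$ as $i\to\infty$.
\end{lem}

\begin{proof}
Let $t\in[-\tau_i/2,-\tau_i/4]$, say $t\in I_l$. By \eqref{flatJ}, both $\|u(t)-H_l(t)\|_{L^1}$ and $\|H_l(t)-H_i(t)\|_{L^\infty}$ are $O(\tau_i^M)$ for every $M$. With \eqref{Pn} this gives
\[
\|H_i(t)-P_n(\cdot,t)\|_{L^1(B_{\sqrt\tau})}\lesssim_n\tau_i^{n/2}.
\]
We have $|\nabla H_i(t)|\lesssim\tau_i^{-1/2}$ and $P_n(0,t)=0$, and $n$ is arbitrary. By interpolation, $H_i(t,0)=O(\tau_i^M)$ on this time interval for every $M$. The function $H_i(\cdot,0)$ is holomorphic and bounded by $\kappa$ on $\{|z|<\tau_i\}$. By the two-constants theorem it is $O(\tau_i^M)$ on $\{|z|\le\tau_i/8\}$ for every $M$. Cauchy's estimates finish the proof.
\end{proof}

\begin{lem}\label{pos}
There are $c,C>0$, independent of $\kappa$, with the following property. If $j$ is large and $2^{n_i}\ge j$, then
\[
\mathfrak c_j(H_{i+2}-H_{i+1})\ge j^{\frac d2-1}\tau_i^{-j-\frac d2}\big(cq_i-C\kappa(\sigma_i+\sigma_{i-1})\big).
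\]
\end{lem}

\begin{proof}
The difference $D=H_{i+2}-H_{i+1}$ solves a linear heat equation with data $J_{i+2}$ at time $t_{i+2}$. Its potential has $\bA$ norm $O(\kappa)$. We claim that, for $|z|<\tau_{i+2}$,
\begin{equation}\label{dyson}
\big\|D(z)-e^{(z-t_{i+2})\Delta}J_{i+2}\big\|_{L^\infty}\lesssim\kappa\,|z-t_{i+2}|^{1-\frac d2}\sigma_i.
\end{equation}
Write $z-t_{i+2}=\ell e^{\mathrm i\vartheta}$ with $|\vartheta|<\pi/2$. Expand $D$ in its Dyson series along this ray, and write each potential as a superposition of plane waves. Up to a plane wave factor, each resulting operator is a Fourier multiplier
\[
\exp\Big(-e^{\mathrm i\vartheta}\sum_\nu\ell_\nu|\xi+\xi_\nu|^2\Big)=\exp\big(-e^{\mathrm i\vartheta}(\ell|\xi+\bar\xi|^2+c')\big).
\]
Here $\ell_\nu\ge0$, $\sum\ell_\nu=\ell$, $\bar\xi\in\R^d$ and $c'\ge0$. The kernel of this multiplier is bounded by $(4\pi\ell)^{-d/2}$. Summing the series gives the bound $(e^{C\kappa\ell}-1)\ell^{-d/2}\|J_{i+2}\|_{L^1}$, which proves \eqref{dyson}.

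Apply Cauchy's formula on the circle $|z|=(1-\frac1j)\tau_{i+2}$. Since $2^{n_i}\ge j$, we have $\tau_{i+2}^{-j}\simeq\tau_i^{-j}$. So the remainder in \eqref{dyson} contributes $O(\kappa\tau_i^{1-j-d/2}\sigma_i\log j)$ to $\mathfrak c_j(D)$, and $\log j\lesssim j^{d/2-1}$.

By \eqref{J}, the free evolution contributes $\int_{I_i}\int\Phi_j(x,\tau)S(t,x)\ud x\ud t$, where
\[
\Phi_j(x,\tau)=\frac1{(2\pi)^d}\int\frac{|\xi|^{2j}}{j!}e^{-\tau|\xi|^2}\cos(x\cdot\xi)\ud\xi.
\]
This formula shows that
\[
|\Phi_j(x,\tau)|\le\Phi_j(0,\tau)\simeq j^{\frac d2-1}\tau^{-j-\frac d2},\qquad
\Phi_j(x,\tau)\ge\Phi_j(0,\tau)\big(1-C|x|\sqrt{j/\tau}\big).
\]
We have $\int\cW^p=\lam^m\int W^p$ and $\int|x|\cW^p\lesssim\lam^m(|a|+\lam)$. By \eqref{ab},
\[
(|a|+\lam)\sqrt{j/\tau}\lesssim2^{-n_i}j^{1/2}\le j^{-1/2}\qquad\text{on }I_i.
\]
Hence $\int\Phi_j\cW^p\gtrsim\Phi_j(0,\tau)\lam^m$ for large $j$. Lemma~\ref{src} controls the contribution of $S-\cW^p$.
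\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Let $n$ be large and $j=2^n$. Let $i_0$ be the first index with $n_{i_0}=n$, and put $\omega_i=\tau_i^{-j-d/2}$. Then $\omega_{i+1}\le10\,\omega_i$ for $i\ge i_0$, and $\sum\omega_i(q_i+\sigma_i)<\infty$ by \eqref{sumq} and \eqref{flatJ}. By Lemma~\ref{van} and Cauchy's estimate,
\[
\sum_{i\ge i_0}\mathfrak c_j(H_{i+2}-H_{i+1})=-\mathfrak c_j(H_{i_0+1})\le\tau_{i_0+1}^{-j}\lesssim\omega_{i_0}.
\]
Insert Lemma~\ref{pos} and use \eqref{sums}. For small $\kappa$ the negative terms are absorbed, and we obtain $\sum_{i\ge i_0}\omega_iq_i\le C\omega_{i_0}$ with $C$ independent of $n$. Consequently
\[
Q(\tau_i)\le C(\tau_i/\tau_{i_0})^j\qquad\text{for }i\ge i_0.
\]
Suppose that $n_{i_0+l}=n$ for some $l\ge1$. By the definition of the partition,
\[
2^{-L(n+1)}<Q(\tau_{i_0+l})\le C(1-\tfrac1j)^{jl}\le Ce^{-l}.
\]
Thus $n_i=n$ for at most $Cn$ indices $i$. This gives $\sum_i2^{-n_i}<\infty$, contradicting \eqref{div}.
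\end{proof}

\section{Proofs of the Main Results}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{dich} and~\ref{flat}, $\lam(t)\sim c\lam_k(\tau)$ for some $k\ge1$ and $c>0$. Therefore $W[a,\lam]-W[a,c\lam_k]\to0$ in $\dot H^1$, and the decomposition follows from Lemma~\ref{mod}(i). By Lemma~\ref{mod}(iv), $\lam^m\|g\|_{L^\infty}\to0$. Hence $\lam^m\|u\|_{L^\infty}\to W(0)=1$. Undoing the normalizations of sign, blow-up time and blow-up point completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $T<\infty$. In Theorem~\ref{aryan} we then have $\sum_j\|\nabla W_j\|_{L^2}^2<2\|\nabla W\|_{L^2}^2$. Every stationary solution satisfies $E(W_j)=\frac1d\|\nabla W_j\|_{L^2}^2$, so \eqref{loss} holds. Theorem~\ref{main} applies, with $m=\frac12$ if $d=3$ and $m=1$ if $d=4$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} S. Albeverio and R. H{\o}egh-Krohn, \emph{Point interactions as limits of short range interactions}, J. Operator Theory 6 (1981).
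\bibitem{Ar} S. Aryan, \emph{Continuous-in-time bubbling for the energy-critical heat flow}, arXiv preprint, December 2025.
\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).
\bibitem{dP5} M. del Pino, M. Musso and J. Wei, \emph{Type II blow-up in the 5-dimensional energy critical heat equation}, Acta Math. Sin. (Engl. Ser.) 35 (2019).
\bibitem{dP3} M. del Pino, M. Musso, J. Wei, Q. Zhang et al., \emph{Type II finite time blow-up for the three dimensional energy critical heat equation}, arXiv:2002.05765.
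\bibitem{dP4} M. del Pino, M. Musso, J. Wei and Y. Zhou, \emph{Type II finite time blow-up for the energy critical heat equation in $\R^4$}, Discrete Contin. Dyn. Syst. 40 (2020).
\bibitem{FHV} S. Filippas, M. A. Herrero and J. J. L. Vel\'azquez, \emph{Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity}, Proc. R. Soc. Lond. A 456 (2000).
\bibitem{FK} S. Filippas and R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Ha5} J. Harada, \emph{A higher speed type II blowup for the five dimensional energy critical heat equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).
\bibitem{Ha6} J. Harada, \emph{A type II blowup for the six dimensional energy critical heat equation}, Ann. PDE 6 (2020).
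\bibitem{HLS} Y. He, Z. Li and C. Song, \emph{Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow}, arXiv:2610.34132.
\bibitem{JK} U. Jeong and T. Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.
\bibitem{JSS} J.-L. Journ\'e, A. Soffer and C. D. Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991).
\bibitem{KM1} K. Kim and F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation}, arXiv:2404.04247.
\bibitem{KM2} K. Kim and F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.
\bibitem{Ki} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.
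\bibitem{MTZ} H. Miura, J. Takahashi and Y. Zhou, \emph{Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions}, arXiv:2612.41244.
\bibitem{Mi} N. Mizoguchi, \emph{Rate of type II blowup for a semilinear heat equation}, Math. Ann. 339 (2007).
\bibitem{RS} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.
\bibitem{Sc} R. Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear heat equation}, J. Funct. Anal. 263 (2012).
\bibitem{WW} K. Wang and J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.
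\end{thebibliography}
\end{document}
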